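\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zone}{\mathrm{zone}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Patrascu}{P\v{a}tra\c{s}cu}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newenvironment{proof}{\trivlist\item[]\emph{Proof}:}%
{\unskip\nobreak\hskip 1em plus 1fil\nobreak$\Box$
\parfillskip=0pt%
\endtrivlist}

\begin{document}

\title{Point Location in 3-d Subdivisions\\ in Logarithmic Time and Almost Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study point location in a convex subdivision of $\IR^3$ of size $n$, with arbitrary real
coordinates and arbitrarily oriented faces.

\begin{itemize}
\item {\bf Point location.}
For every constant $\eps>0$, we give a data structure with \emph{optimal} $O(\log n)$ worst-case
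query time and $O(n^{1+\eps})$ space. With this much space, the best previous query time was
$O(\log^2 n)$, due to Preparata and Tamassia (1992) and Goodrich and Tamassia (1998).
Up to the factor $n^\eps$ in space, this answers Problem~13 of The Open Problems Project.

\item {\bf Applications.}
Exact nearest neighbor queries in 3-d, and membership and extreme-point queries for 4-d polytopes,
take logarithmic time with space almost linear in the actual size of the Voronoi diagram or polytope.
\end{itemize}

Our solution resembles the coordinate-by-coordinate universe reduction that Chan, Nekrich, Rahul, and
Tsakalidis (ICALP 2018) devised for axis-aligned boxes, but runs in a dual plane.
The recursion is steered by a new charging argument, which measures how much the cross-section of
each cell changes its shape.
\end{abstract}

\thispagestyle{empty}
\newpage

\section{Introduction}

\subsection{Point location in 3-d}

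A \emph{convex subdivision} is a decomposition of $\IR^3$, or of a convex polytope, into convex
polyhedral cells that meet face to face. Its size $n$ is the total number of vertices, edges, faces,
and cells. In the \emph{point location} problem, we store the subdivision so that a cell containing
a query point can be found quickly.

The planar problem has had optimal solutions, with linear space and $O(\log n)$ query time, since the
1980s~\cite{k83,egs86,st86}. One dimension higher, a basic question has remained:
\begin{center}
{\em ``Can 3-d queries be answered in $O(\log n)$ time with close to linear space?''}
\end{center}
With the space required to be $O(n)$, this is Problem~13 of The Open Problems Project~\cite{mo01};
see also Snoeyink's survey~\cite{snoeyink}.

\subparagraph*{General subdivisions.}
Preparata and Tamassia~\cite{pt92} swept a plane through the subdivision and made a dynamic planar
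structure persistent. This gave $O(\log^2 n)$ query time with $O(n\log^2 n)$ space.
Goodrich and Tamassia~\cite{gt98} lowered the space to $O(n\log n)$.
Logarithmic query time is easy with roughly quadratic space, by overlaying the projections of all edges.
In the plane, a logarithmic factor can be removed by fractional cascading, but Chazelle and
Liu~\cite{cl04} showed that this technique has no general space-efficient analogue one dimension up.

\begin{itemize}
\item We obtain a structure with $O(\log n)$ query time and $O(n^{1+\eps})$ space, for any constant
$\eps>0$. The query time is {\em optimal} in the algebraic decision tree model.
\item More generally, for any integer $1\le h\le\log n$, we obtain $2^{O(h)}\log n$ query time with
$O(n^{1+6/h}\log^7 n)$ space. For example, $n^{1+o(1)}$ space suffices for $O(\log n\log\log n)$ query time.
\end{itemize}

We do not achieve linear space, so the question in~\cite{mo01} stays open in its literal form.
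Our preprocessing time is polynomial, and we have not tried to optimize it.

\subparagraph*{Restricted inputs.}
Better bounds were known under extra assumptions. If the cells have no cyclic overlaps in the vertical
direction, Chazelle~\cite{c85} obtained linear space with $O(\log^2 n)$ query time.
Aronov {\em et al.}~\cite{abers16} sped up the queries that lie far from all faces.
Chan and \Patrascu~\cite{cp09} sped up point location for integer coordinates in the word RAM.
For axis-aligned boxes, Chan, Nekrich, Rahul, and Tsakalidis~\cite{cnrt18} achieved $O(\log n)$ query
time and linear space. We make no assumption on the order, shape, precision, or orientation of the cells.

\subparagraph*{Nearest neighbors and polytopes.}
The Voronoi diagram of $N$ points in 3-d can have any size $V$ from linear to quadratic in $N$.
The structure of~\cite{gt98} answers nearest neighbor queries in $O(\log^2N)$ time with $O(V\log V)$ space.

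\begin{itemize}
\item We obtain $O(\log N)$ query time with $O(V^{1+\eps})$ space, and similar bounds for membership
and extreme-point queries on a 4-d convex polytope.
\end{itemize}

\subsection{Our techniques}

\subparagraph*{The orthogonal case.}
Our recursion resembles the method of Chan {\em et al.}~\cite{cnrt18}, which cuts the universe into
polynomially many slabs along one axis. Box pieces that reach a slab boundary go into
lower-dimensional structures, and boxes inside a slab are handled recursively. An auxiliary query,
whose correctness rests on disjointness, selects the subproblem to enter. The axes take turns, and each
step shrinks one of them by a polynomial factor. As a result, a step can afford a full
logarithmic-time search.

\subparagraph*{The recursion in a dual plane.}
Slanted cells cross too many slabs for this to work directly. Following~\cite{pt92}, we view $x$ as time.
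Suppose that a cell lasts through a time interval. Its projection is then described by a $y$-range at
the start and a $y$-range at the end, that is, by an \emph{axis-aligned rectangle} in a dual plane.
(Chan and \Patrascu~\cite{cp09} likewise shrink either the left or the right universe of a planar slab.)
We cut the dual plane into $F$ columns and $F$ rows, where $F$ is a small power of $n$.
The cells whose rectangles cross a given grid line are all pierced by one vertical line, and so are easy
to search. The remaining cells are handled recursively. We aim for the recurrence
\[
Q(U_0,U_1)\le O(1)\cdot\max\{Q(U_0/F,U_1),\,Q(U_0,U_1/F)\}+O(\log n),
\]
which has constant depth and hence solves to $O(\log n)$.

\subparagraph*{Choosing the subproblem.}
The difficulty is that a query point dualizes to a line, which may visit every row and column.
We need to learn where on this line the answer lies. Here we use the fact that the cells fill space.
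We give each cell a \emph{charge} that measures how much the relative positions of its edges change.
Over its whole life, a cell has charge $O(1)$, whatever its coordinates are.
As we walk vertically through cells of small total charge, our position on the dual line can move far
only if we pass a very wide cell (Lemma~\ref{lem:step}). Wide cells are again easy to search.
There may be too many to store, but we can select a small set of them, called \emph{shields},
that narrows the choice to $O(1)$ rows and columns (Lemma~\ref{lem:key}).

\subparagraph*{Getting started.}
This search must be handed a cell that is separated from the query point by little charge.
We obtain one by solving the same problem in a shorter time interval, where the total charge is smaller.
This gives a second recursion, also of constant depth.

\section{Searching in One Slab}\label{sec:slab}

\subsection{Preliminaries}

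We may assume that the input is a triangulation of a convex polytope into $n$ tetrahedra, called
\emph{cells}, that no face is vertical, and that the vertices have distinct $x$-coordinates.
We may also assume that the query point $q$ is inside the polytope and in general position
(see Appendix~\ref{app:model}). All projections are onto the $xy$-plane, and $\bar q$ is the projection
of $q$. A cell or face \emph{covers} the points of its projection. The \emph{ray} of $q$ goes upward from $q$,
so the first cell that it meets is the one containing $q$. We fix an integer $1\le h\le\log n$ and put
$F=\lceil n^{1/h}\rceil$.

Besides planar point location~\cite{k83}, we need two tools. A set of cells is \emph{pierced} if the
interiors of their projections have a common point.

\begin{lemma}\label{lem:pierced}
A pierced set of $m$ cells can be stored in $O(m\log^2 n)$ space so that the first of them met by the ray
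of $q$, if any, can be found in $O(\log n)$ time.
\end{lemma}

\begin{lemma}\label{lem:hit}
(Lov\'asz~\cite{l75}) Suppose that the elements of a finite set have nonnegative weights with sum $W$, and that
each of $M$ given subsets has weight at least $1$. Then the greedy algorithm finds at most $W(1+\ln M)$
elements that hit all $M$ subsets.
\end{lemma}
Lemma~\ref{lem:pierced} combines known techniques and is proved in Appendix~\ref{app:pierced}.

\subparagraph{Long cells, short cells, and charges.}
We call $x$ the \emph{time}, and use \emph{left} and \emph{right} for smaller and larger $y$.
An edge, face, or cell is \emph{alive} in the interior of its $x$-range.
For an edge $e$, let $y_e(x)$ be the linear function whose graph contains the projection of $e$.

The \emph{critical times} of a cell $\kappa$ are the $x$-coordinates of its vertices and the times at which
the projections of two opposite edges of $\kappa$ cross. There are at most seven. Between two consecutive
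ones, $\kappa$ has three or four live edges, in a fixed strict left-to-right order.
Let $a$ and $b$ be the leftmost and rightmost of them, the \emph{extreme edges}.
The \emph{relative position} of a live edge $e$ of $\kappa$ is
\[
t_e(x)=\frac{y_e(x)-y_a(x)}{y_b(x)-y_a(x)}\in[0,1].
\]
As a ratio of linear functions, it is monotone between consecutive critical times.

A \emph{slab} is an open time interval $J$. The cells alive at some time in $J$ are of two kinds:
\begin{itemize}
\item {\em Short cells} have a critical time in $J$.
\item {\em Long cells} have none, and so are alive throughout $J$. Their live faces are called \emph{long faces}.
\end{itemize}
The \emph{charge} $\chi_J(\kappa)$ is the total variation over $J$ of the relative positions in $\kappa$, summed
over the live edges and over the intervals between critical times. Thus $\chi_{\IR}(\kappa)=O(1)$.

A \emph{stack} over a point $p$ is a sequence of cells met consecutively, going upward, by the vertical line
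through $p$. Whenever we speak of a stack over $p$, the point $p$ lies on no projected edge.
A stack over a point with time in $J$ is \emph{calm} in $J$ if its cells are long and their charges sum
to at most $1/32$.

\subparagraph{Anchored queries.}
Let the time of $q$ lie in $J$. An \emph{anchor} for $q$ in $J$ is a long cell $\alpha$ met by the ray of $q$,
such that the cells met before $\alpha$ form a calm (possibly empty) stack.
In this section we fix $J$ and a set of long cells, called \emph{targets}, and solve the following problem.

\begin{quote}
Given $q$ and an anchor $\alpha$, find a cell $\beta$ that the ray meets no later than $\alpha$, such that the
ray meets no target before $\beta$.
\end{quote}
The cell $\beta$ need not be a target. However, if $q$ lies in a target, then $\beta$ is that target.

\subparagraph{The dual plane.}
Rescale time so that $J=(0,1)$. The dual of a line $y=\ell(x)$ is the point $(\ell(0),\ell(1))$, and we write
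$e^*=(y_e(0),y_e(1))$ for an edge $e$. The dual of a point $p=(x,y)$ with $x\in J$ is the line
\[
L(p)=\{(u,v): (1-x)u+xv=y\},
\]
which has negative slope. A line passes to the left of $p$ exactly when its dual point is below $L(p)$.
We write $P=(P_0,P_1)$ for dual points, and compare them coordinatewise.

A long cell $\kappa$ with extreme edges $a,b$ has $a^*\le b^*$ and $a^*\ne b^*$. Its \emph{rectangle} is
$R(\kappa)=\{P: a^*\le P\le b^*\}$. Similarly, a long face $\varphi$ has the same two live edges $e,e'$
throughout $J$, with $e^*\le e'^*$. If $\varphi$ covers $p$, then the segment $e^*e'^*$ meets $L(p)$ in one
point, which we call the \emph{trace} of $p$ on $\varphi$.

The next lemma says that the trace moves only a little across a cell, unless that cell is wide.

\begin{lemma}\label{lem:step}
Let $\kappa$ be a long cell with extreme edges $a,b$ and charge $\chi\le 1/32$. Let $P$ and $P'$ be the traces
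of $p$ on the faces through which the vertical line through $p$ enters and leaves $\kappa$.
Let $(u,v)$ be below $L(p)$ and $(u',v)$ be above it. Suppose that the segment $PP'$ contains a point $X$ with
$u\le X_0\le u'$. Then $X\in R(\kappa)$, and at least one of the following holds:
\begin{quote}
\begin{itemize}
\item[(R)] $b^*_0>u'$ and $b^*_1>v$;
\item[(L)] $a^*_0<u$ and $a^*_1<v$;
\item[(S)] $|P_0-P'_0|\le 8\chi\,(u'-u)$.
\end{itemize}
\end{quote}
\end{lemma}

\begin{proof}
Let $p=(x,y)$ and $d_i=b^*_i-a^*_i$ for $i=0,1$. Write $P=(1-\lambda)e^*+\lambda e'^*$ and put
$T=(1-\lambda)t_e+\lambda t_{e'}$, extended to times $0$ and $1$ by continuity. Then $P_i=a^*_i+T(i)d_i$.
The function $T$ takes values in $[0,1]$ and varies by at most $\chi$. Define $T'$ from $P'$ in the same way.
Both points lie on $L(p)$, so $T(x)=T'(x)$. Hence $|P_i-P'_i|\le 2\chi d_i$ for $i=0,1$.
Since also $(1-x)|P_0-P'_0|=x|P_1-P'_1|$, we get
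\begin{equation}\label{eq:step}
|P_0-P'_0|\le 2\chi\cdot\min\left\{d_0,\ \frac{x}{1-x}\,d_1\right\}.
\end{equation}

The point $X$ is a convex combination of $P$ and $P'$. So $X_i=a^*_i+\theta_i d_i$, where
$\theta_0,\theta_1\in[0,1]$ and $|\theta_0-\theta_1|\le\chi$. In particular, $X\in R(\kappa)$.
Either both $\theta_i$ are at most $3/4$, or both are at least $1/4$.

In the first case, $d_i\le 4(b^*_i-X_i)$ for $i=0,1$. Suppose that (R) fails. If $b^*_0\le u'$, then
$d_0\le 4(u'-u)$. Otherwise $b^*_1\le v$, and
\[
d_1\le 4(v-X_1)\le 4\,\frac{1-x}{x}\,(u'-u),
\]
because $L(p)$ has slope $-(1-x)/x$ and reaches height $v$ between $u$ and $u'$.
Either way, (\ref{eq:step}) gives (S). The second case is symmetric and gives (L) or (S).
\end{proof}

\subsection{The grid recursion}

\subparagraph{Seeds.}
Fix a non-critical time $x_0\in J$. The cross-section at time $x_0$ is a planar convex subdivision with no
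vertical edge. Its edges come from faces of the input, and its vertices from edges of the input.
We use its \emph{separating chains}~\cite{lp77,egs86}. Number the cells alive at time $x_0$ as
$c_1,c_2,\ldots$, so that each comes after the cells directly below it, and write $\ind(c_k)=k$.
Let $\Gamma_0$ be the lower boundary of the cross-section. The chain $\Gamma_{k-1}$ contains the lower
boundary of $c_k$, and replacing it by the upper boundary of $c_k$ gives $\Gamma_k$.
Each $\Gamma_k$ is a left-to-right monotone path of faces.

A \emph{seed} is a pair $(k,w)$, where $c_k$ is a target or a short cell, and $w$ is one of its two extreme
edges at time $x_0$. The \emph{position} of the seed is $w^*$.

\subparagraph{Skeleton of the structure.}
Sort the distinct first coordinates of the seed positions. Put a \emph{marker} strictly between every two
consecutive values, and one beyond each end. Build a tree of fan-out at most $F$ and height $O(h)$ whose leaves
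are the intervals between consecutive markers. Each tree node stands for the union of its leaves.
Build a second tree in the same way for the second coordinates.

A \emph{box} is a product $I_0\times I_1$ of nodes from the two trees. Its targets are those whose rectangles it
contains, and its seeds are those whose positions it contains. We keep only the boxes that have a target.
The children of $I_0$ cut the box into \emph{columns}, and the children of $I_1$ cut it into \emph{rows}.
Rows and columns are called \emph{strips}, and are boxes themselves. The markers bounding the strips form the
\emph{grid} of the box.

Suppose that the rectangle of a target crosses the grid line of a first-coordinate marker $u$.
Then $y_a(0)<u<y_b(0)$, so the point $(0,u)$ is interior to the projection of the target.
(A cross-section of positive width does not occur at either end of a cell's $x$-range.)
The same holds for $(1,v)$ and a second-coordinate marker $v$. Hence the targets of the box that cross a given
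grid line form a pierced set. We store each such set by Lemma~\ref{lem:pierced}.

A box is \emph{thin} if $I_0$ or $I_1$ is a leaf. They cannot both be leaves, since $a^*\ne b^*$ for a target.
Nothing more is stored for a thin box. The rest of the construction is carried out for every other box.

\subparagraph{Zones.}
The $O(F^2)$ grid vertices of the box are dual to lines in the $xy$-plane. Over $J$, the leftmost and rightmost
of these lines bound a trapezoid, which contains the part over $J$ of the projection of every target of the box.
We triangulate the arrangement of the lines inside this trapezoid into $O(F^4)$ open triangles, and build a
planar point location structure on them.

Fix a triangle $\Delta$. Every grid vertex is either below $L(p)$ for all $p\in\Delta$, or above it for all
$p\in\Delta$. A column $[u,u')$ is \emph{steep} if the grid has a marker $v$ with $(u,v)$ below these lines and
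$(u',v)$ above them. We fix one such $v$ for each steep column; conditions (R) and (L) for the column refer to
these values $u,u',v$.

We group the columns into \emph{zones}, numbered $1,\ldots,g$ in order. Each steep column is a zone, and so is
each maximal sequence of consecutive non-steep columns. Of two consecutive zones, at least one is a steep column.
For a dual point $P$, let $\zone(P)$ be the zone containing $P_0$. It is $0$ or $g+1$ if $P_0$ lies before or
after all the columns.

The \emph{strip of a zone} is defined as follows. For a steep column, it is the column. Over any other zone,
$L(p)$ crosses no horizontal grid line, so it stays in one row or stays outside the box. The strip is that row,
if there is one. Thus a point of $L(p)$ inside the box lies in the strip of its zone.
We store the zones and their strips with $\Delta$.

\begin{lemma}\label{lem:zones}
Let $p,p'\in\Delta$, $P\in L(p)$, and $P'\in L(p')$.
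\begin{itemize}
\item[(a)] If $P\le P'$, then $\zone(P)\le\zone(P')\le\zone(P)+2$.
\item[(b)] If $3\le\zone(P)\le g-2$, then $P$ lies in the box.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first inequality is clear. If the second fails, there is a steep column with $P_0<u$ and $u'\le P'_0$.
The line $L(p)$ is decreasing and passes above $(u,v)$, so $P_1>v$. Then $P'\ge(u',v)$, which puts $P'$ above
$L(p')$, a contradiction.

(b) There is a steep column on each side of $P$. So $L(p)$ crosses a horizontal grid line both before and
after $P$.
\end{proof}

\subparagraph{Probes.}
A calm stack over $p\in\Delta$ \emph{crosses} a steep column if the traces of $p$ on the bottom face and the top
face of the stack lie in zones on opposite sides of the column. A value $\xi$ in the column is \emph{good} for
$p$ and this stack if some cell $\kappa$ of the stack satisfies (R) or (L), and $R(\kappa)$ contains the point of
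$L(p)$ with first coordinate $\xi$.

\begin{lemma}\label{lem:probes}
Every steep column has a set of $O(\log n)$ values, called its \emph{probes}, that contains a good value for
every $p\in\Delta$ and every calm stack over $p$ crossing the column.
\end{lemma}

\begin{proof}
Divide the column into $4n$ equal parts, and take their midpoints as candidates. Each cell of the stack gives an
interval between the first coordinates of its two traces, and these intervals cover the column.
By Lemma~\ref{lem:step}, a candidate that is not good lies in the interval of a cell satisfying (S).
There are at most $n$ such intervals, and their total length is at most $(u'-u)/4$ because the stack is calm.
So they contain at most $2n$ candidates, and at least half of the candidates are good.

The point of $L(p)$ with first coordinate $\xi$ lies in $R(\kappa)$ exactly when $a^*_0\le\xi\le b^*_0$ and $p$
lies between the lines dual to $(\xi,a^*_1)$ and $(\xi,b^*_1)$. Hence the set of good candidates is determined by
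the first and last cell of the stack, together with the position of $p$ among $O(n^2)$ lines, including the
projected edges. So only $n^{O(1)}$ different sets occur. Apply Lemma~\ref{lem:hit} with weight $1/(2n)$ on each
candidate.
\end{proof}

\subparagraph{Fronts.}
A \emph{run} of $\Gamma_k$ is a maximal subpath consisting of long faces. The faces of a run keep their
left-to-right order throughout $J$. So their projections over $J$ have disjoint interiors, and their dual segments
form a path that is nondecreasing in both coordinates. In particular, any two points of this dual path are
comparable.

The faces of a run whose projections meet $\Delta$ form a \emph{front}, provided there are any.
A front $\Phi$ of $\Gamma_k$ may have a \emph{successor} in $\Gamma_{k+1}$:
\begin{itemize}
\item Suppose that $c_{k+1}$ is long and its lower boundary lies in the run of $\Phi$. Replacing this lower boundary
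by the upper one gives a run of $\Gamma_{k+1}$ with the same projection over $J$. The successor is the front of that
run, and we say that $\Phi$ \emph{sweeps} $c_{k+1}$.
\item Otherwise, if $\Phi$ is also a front of $\Gamma_{k+1}$, then it is its own successor.
\item In all other cases, $\Phi$ has no successor.
\end{itemize}

\begin{lemma}\label{lem:fronts}
Let $p\in\Delta$ lie on no projected edge, and let $\Phi$ be a front of $\Gamma_k$ with a face $\varphi$
covering $p$.
\begin{itemize}
\item[(a)] If $\Phi$ has a successor, then the successor has a face $\varphi'$ covering $p$. If $\Phi$ sweeps a cell
covering $p$, then the vertical line through $p$ enters this cell through $\varphi$ and leaves it through $\varphi'$.
Otherwise $\varphi'=\varphi$.
\item[(b)] If $\Phi$ has no successor and $\varphi$ is not a face of $c_{k+1}$, then there is a seed $(k+1,w)$ such that
$w$ lies on the run of $\Gamma_{k+1}$ containing $\varphi$, and $w^*\in L(p')$ for some $p'\in\Delta$.
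\end{itemize}
\end{lemma}

\begin{proof}
(a) The face $\varphi$ is the only face of its run that covers $p$. If a swept cell covers $p$, its entry face is in
the run and so equals $\varphi$, and its exit face is in the successor. In every other case $\varphi$ stays in the front.

(b) If $c_{k+1}$ were long, it would either be swept or change a different run, and $\Phi$ would have a successor.
So $c_{k+1}$ is short. By symmetry, assume that $\varphi$ lies to the left of $c_{k+1}$ on $\Gamma_k$, and let $w$ be the
left extreme edge of $c_{k+1}$ at time $x_0$. The chains $\Gamma_k$ and $\Gamma_{k+1}$ agree to the left of $w$.
The fronts containing $\varphi$ in these two chains differ, so one of them has a face to the right of $w$.
It follows that the subpath from $\varphi$ to $w$, which is common to both chains, consists of long faces.
It also follows that $w$ lies between two faces of one run whose projections both meet $\Delta$.
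Since $\Delta$ is convex, the projection of $w$ contains a point $p'\in\Delta$.
\end{proof}

\subparagraph{Shields.}
A front is \emph{near} zone $j$ if some point of $\Delta$ has a trace on one of its faces in a zone between $j-4$ and
$j+4$. By Lemma~\ref{lem:zones}(a), all traces of points of $\Delta$ on such a front lie in zones between $j-6$ and $j+6$.

For each seed $(k,w)$ of the box and each steep column, say zone $j$, we define a set $S$ of cells.
Start from the front of the run of $\Gamma_k$ through $w$, if there is one. Follow successors for as long as they exist
and all fronts so far are near zone $j$. Let $S$ be the set of cells swept by these near fronts.
For each probe $\xi$ of the column we select up to two cells:
\begin{itemize}
\item {\em Right shield.} Among the cells of $S$ that satisfy (R) and have $a^*_0\le\xi$, one with the smallest $a^*_1$.
\item {\em Left shield.} Among the cells of $S$ that satisfy (L) and have $b^*_0\ge\xi$, one with the largest $b^*_1$.
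\end{itemize}
All cells selected in this way are the \emph{shields} of $\Delta$. The chains, the fronts, and the sets $S$ are not stored.

The right extreme edge of a right shield passes strictly to the right of the closure of $\Delta$, by (R).
So if this shield covers a point of $\Delta$, then some corner of $\Delta$ lies strictly between its extreme edges, and is
interior to its projection. The same holds for a left shield. The shields whose projections meet $\Delta$ are therefore
the union of three pierced sets, which we store by Lemma~\ref{lem:pierced}.

\subparagraph{Query algorithm.}
The following lemma lets us discard all but $O(1)$ strips.

\begin{lemma}\label{lem:key}
Let $\kappa_0,\kappa_1,\ldots,\kappa_r$, with $r\ge1$, be a stack of long cells over $p\in\Delta$, where $\kappa_0$ is a
target of the box. Suppose that $\kappa_1,\ldots,\kappa_{r-1}$ is calm and contains no shield of $\Delta$.
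Let $\varphi_s$ be the face between $\kappa_{s-1}$ and $\kappa_s$, and let $i_s$ be the zone of the trace of $p$ on
$\varphi_s$. If $7\le i_1\le g-6$, then $|i_r-i_1|\le8$.
\end{lemma}

\begin{proof}
If $|i_t-i_1|\le2$ for all $t\le r$, we are done. Otherwise let $t$ be the first index with $|i_t-i_1|\ge3$.
Some steep column, say zone $j$ with $|j-i_1|\le2$, lies strictly between zones $i_1$ and $i_t$.
The calm stack $\kappa_1,\ldots,\kappa_{t-1}$ crosses it. By Lemma~\ref{lem:probes}, there are a probe $\xi$ and a cell
$\kappa_s$, with $1\le s<t$, such that $\kappa_s$ satisfies (R) or (L) and $R(\kappa_s)$ contains the point $X\in L(p)$
with $X_0=\xi$. By symmetry, assume (R).

{\em Finding a seed.} The cells of the stack are long, so they are adjacent in the same way at time $x_0$, and their
indices increase. The face $\varphi_l$ lies on $\Gamma_k$ for $\ind(\kappa_{l-1})\le k<\ind(\kappa_l)$.
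For $\ind(\kappa_0)\le k<\ind(\kappa_s)$, let $\Phi_k$ be the front of $\Gamma_k$ containing the corresponding face
$\varphi_l$. Here $l\le s<t$, so $|i_l-i_1|\le2$, and every $\Phi_k$ is near zone $j$.
The last of these fronts sweeps $\kappa_s$. By Lemma~\ref{lem:fronts}(a), if an earlier front $\Phi_k$ has a successor,
then that successor is $\Phi_{k+1}$.

Let $k_0$ be the largest index with $\ind(\kappa_0)<k_0<\ind(\kappa_s)$ such that $\Phi_{k_0-1}$ has no successor.
If there is none, let $k_0=\ind(\kappa_0)$. We claim that the run of $\Phi_{k_0}$ passes through the edge $w$ of a seed
$(k_0,w)$ of the box.

If $k_0=\ind(\kappa_0)$, take an extreme edge of the target $\kappa_0$.
Otherwise, let $\varphi_l$ be the face of the stack in $\Phi_{k_0-1}$. We have $c_{k_0}\ne\kappa_l$, because $\kappa_l$
would have been swept. So $\varphi_l$ is not a face of $c_{k_0}$, and Lemma~\ref{lem:fronts}(b) gives a seed $(k_0,w)$ on
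the run of $\Phi_{k_0}$, with $w^*\in L(p')$ for some $p'\in\Delta$. The point $w^*$ is comparable with the trace of $p$ on
$\varphi_l$. By Lemma~\ref{lem:zones}(a), $|\zone(w^*)-i_1|\le4$. By Lemma~\ref{lem:zones}(b), $w^*$ lies in the box.
This proves the claim.

{\em Finding a shield.} The set $S$ of this seed and column contains $\kappa_s$. This cell satisfies (R), and the dual
of its left extreme edge is at most $X$. Hence the right shield $\sigma$ for $\xi$ exists, and its left extreme edge $a$
also has $a^*\le X$. So $a$ does not pass to the right of $p$. By (R), the right extreme edge of $\sigma$ does.
Thus $\sigma$ covers $p$.

Now apply Lemma~\ref{lem:fronts}(a) to the successive near fronts from $\Phi_{k_0}$ to the one that sweeps $\sigma$.
Their faces covering $p$ are consecutive on the vertical line through $p$. They start at one of
$\varphi_1,\ldots,\varphi_s$ and end at the entry face of $\sigma$. So $\sigma$ lies above $\kappa_0$.
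Being a shield, $\sigma$ is not one of $\kappa_1,\ldots,\kappa_{r-1}$, so it is $\kappa_r$ or lies above $\kappa_r$.
Since $r>s$, the face $\varphi_r$ belongs to one of these near fronts. Therefore $|i_r-j|\le6$, and $|i_r-i_1|\le8$.
\end{proof}

To answer a query, we maintain a cell $\beta$, initially the anchor. Whenever a search by Lemma~\ref{lem:pierced} returns a
cell that the ray meets before $\beta$, this cell becomes $\beta$. We stop as soon as $\beta$ contains $q$.
We start at the box formed by the two roots, and visit a box as follows:

\begin{enumerate}
\item Suppose that the box is thin. If $I_0$ is a leaf with seed value $u$, select the row (if any) containing the point of
$L(\bar q)$ with first coordinate $u$. If $I_1$ is a leaf, select a column symmetrically. Go to step~4.
\item Find the triangle $\Delta$ containing $\bar q$, and return if there is none. Search the three sets of shields of $\Delta$.
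\item Let $i$ be the zone of the trace of $\bar q$ on the face through which the ray enters $\beta$.
Select the strips of zones $i-8,\ldots,i+8$, of the first six zones, and of the last six zones.
\item For each selected strip, search the targets that cross its two bounding grid lines. Then visit the strip recursively,
if it has a target.
\end{enumerate}

To see that this is correct, suppose that the ray meets a target $\tau$ before the final $\beta$. Then it meets $\tau$ before
$\beta$ at all times. Let $P\in R(\tau)$ be the trace of $\bar q$ on the face through which the ray leaves $\tau$.

Consider a visited box that has $\tau$ as a target, such as the first one. We claim that some selected strip contains $P$.
If the box is thin, say with $I_0$ a leaf, then all of $R(\tau)$ has first coordinate $u$, and step~1 computes $P$ itself.
Otherwise, after step~2 the ray meets no shield of $\Delta$ before $\beta$. The cells before $\beta$ also come before the
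anchor, so they form a calm stack. Lemma~\ref{lem:key} thus applies to the stack from $\tau$ to $\beta$, and step~3 selects
the strip of the zone of $P$. This proves the claim.

If $R(\tau)$ crossed a bounding line of that strip, step~4 would move $\beta$ to $\tau$ or to an earlier cell.
So $\tau$ is a target of the strip, and the strip is visited. Repeating the argument gives an infinite descent in the two
trees, which is impossible.

\subparagraph{Query time analysis.}
A visit takes $O(\log n)$ time, for one planar point location, $O(1)$ binary searches, and $O(1)$ uses of
Lemma~\ref{lem:pierced}. It makes at most $29$ recursive calls, each of which descends one level in one of the two trees.
The total time is $2^{O(h)}\log n$.

\subparagraph{Space analysis.}
Consider a box with $m'$ seeds. It has at least one and at most $m'$ targets. It has $O(F^4)$ triangles, each with at most
$F$ steep columns, and hence $O(m'F^5\log n)$ shields in all. By Lemma~\ref{lem:pierced}, the box takes
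$O(m'F^5\log^3n)$ space. Each seed belongs to $O(h^2)$ boxes. We have proved:

\begin{theorem}\label{thm:slab}
Consider a slab with at most $m$ targets and short cells, where $m\ge1$. There is a data structure of size
$O(mF^5h^2\log^3n)$ that answers anchored queries in $2^{O(h)}\log n$ time.
\end{theorem}

Apart from logarithmic factors, the size does not depend on the number of long cells that are not targets.
This allows us to build the structure for many slabs.

\section{Point Location in 3-d}\label{sec:main}

\subparagraph{Preliminaries.}
The \emph{weight} of a slab $J$ is
\[
\mu(J)=\sum_\kappa\Big(\chi_J(\kappa)+\text{the number of critical times of $\kappa$ in $J$}\Big).
\]
This is a measure on the time axis, of total mass $O(n)$. A slab $J$ has at most $\mu(J)$ short cells.

Call a time a \emph{tick} if it is critical for some cell, or if some non-constant relative position equals a multiple of
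$1/(64n)$ at that time. There are $O(n^2)$ ticks. A cell has at most two non-constant relative positions at any time, so a
slab without ticks has weight at most $1/32$.

\subparagraph{Data structure.}
We build a tree of slabs, whose root is the interior of the $x$-range of the input. Every cell is short in the root.
A slab of weight at most $1/32$ is a leaf. For any other slab $J$, we take the $F-1$ quantiles of $\mu$ in $J$, and cut $J$ at
the ticks nearest to each quantile on either side (or at the quantile itself, if it is a tick).
This gives at most $2F$ children. Each child has weight at most $\mu(J)/F$ or contains no tick. So the tree has height $O(h)$.

For each internal node $J$ we construct the following:
\begin{enumerate}
\item {\em Net.} Consider the stacks, over points with time in $J$, that consist of long cells and are not calm in $J$.
There are $O(n^4)$ of them. Give each long cell $\kappa$ the weight $32\chi_J(\kappa)$. By Lemma~\ref{lem:hit}, some set
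$N_J$ of $O(\mu(J)\log n)$ cells hits all these stacks.
\item {\em Marked cells.} A cell is \emph{marked} in $J$ if it is short in $J$, shares a face with a cell that is short in $J$,
or belongs to $N_J$. There are $O(\mu(J)\log n)$ marked cells.
\item {\em Slab structures.} For each child $J'$ of $J$, we build the structure of Theorem~\ref{thm:slab}.
Its targets are the cells that are marked in $J$ and long in $J'$.
\end{enumerate}
We also build a planar point location structure for the projection of the upper boundary of the input.

\subparagraph{Query algorithm.}
The answer in a child slab serves as the anchor in its parent.

\begin{lemma}\label{lem:up}
Let $J'$ be a child of $J$, and let $\beta$ be the answer to an anchored query for $q$ in $J'$.
Then $\beta$ contains $q$, or $\beta$ is an anchor for $q$ in $J$.
\end{lemma}

\begin{proof}
Suppose that $\beta$ does not contain $q$. The cells that the ray meets before $\beta$ form a nonempty stack.
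They are long in $J'$ and are not targets, so they are not marked in $J$. Hence they are long in $J$.
So is $\beta$, which shares a face with the last of them. The stack avoids $N_J$, and is therefore calm in $J$.
\end{proof}

To locate a point $q$, we proceed as follows:
\begin{enumerate}
\item Find the leaf slab containing the time of $q$, by binary search.
\item Find the topmost cell covering $\bar q$, by planar point location. This cell is an anchor in the leaf, since a leaf
has no short cells and has total charge at most $1/32$.
\item Answer the anchored query in the current slab. If the returned cell contains $q$, report it.
Otherwise, repeat this step in the parent slab, with the returned cell as the anchor.
\end{enumerate}
The root has no long cells and hence no anchors. By Lemma~\ref{lem:up}, the cell containing $q$ is thus reported at a child of
the root at the latest.

\subparagraph{Query time analysis.}
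Steps~1 and~2 take $O(\log n)$ time. Step~3 is executed $O(h)$ times. By Theorem~\ref{thm:slab}, the total is $2^{O(h)}\log n$.

\subparagraph{Space analysis.}
An internal node $J$ has at most $2F$ children, each with $O(\mu(J)\log n)$ targets and short cells.
Their structures take $O(\mu(J)F^6h^2\log^4n)$ space together. The weights on one level of the tree sum to $O(n)$, and there
are $O(h)$ levels. The total is $O(nF^6h^3\log^4n)$. Since $F\le 2n^{1/h}$ and $h\le\log n$, we conclude:

\begin{theorem}\label{thm:main}
Given a convex subdivision of size $n$ in 3-d and an integer $1\le h\le\log n$, there is a data structure for point location
with $O(n^{1+6/h}\log^7n)$ space and $2^{O(h)}\log n$ query time. In particular, for every constant $\eps>0$, there is one with
$O(n^{1+\eps})$ space and $O(\log n)$ query time.
\end{theorem}

Applications are given in Appendix~\ref{app:final}.

\newpage
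\section*{\Huge{Appendix}}
\appendix

\section{On the Model}\label{app:model}

We work in the real RAM. A word holds a real number or a pointer, and arithmetic operations and comparisons take unit time.
We do not use the floor function or hashing. An algebraic decision tree needs depth $\Omega(\log n)$ to distinguish
$\Omega(n)$ cells, which is the sense in which our query time is optimal. Every object in the construction comes from an
explicit family of polynomial size, so the preprocessing takes deterministic polynomial time.

\subparagraph*{Unbounded subdivisions.}
Map $q\in\IR^3$ to the ray through $(q,1)\in\IR^4$. The cells become polyhedral cones that subdivide a halfspace.
Intersecting these cones with the facets of the cube $[-1,1]^4$ gives $O(1)$ subdivisions of 3-d boxes, each of size $O(n)$.
A query is sent to one of them by dividing $(q,1)$ by its largest absolute coordinate.

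\subparagraph*{Triangulating.}
Order the vertices arbitrarily. Triangulate each face from its first vertex, and then each cell from its first vertex.
This standard construction gives a face-to-face triangulation. By Euler's formula, a cell with $f$ faces gives $O(f)$
tetrahedra, so there are $O(n)$ in all. Each tetrahedron records the cell it came from.

\subparagraph*{General position.}
After a generic linear change of coordinates, no face is vertical and the vertices have distinct $x$-coordinates.
Queries outside the polytope are detected by planar point location in its upper and lower boundaries.
Any other query $q$ is perturbed symbolically~\cite{em90} to $q+\delta(o-q)+(\delta^2,\delta^3,\delta^4)$, where $o$ is a fixed
interior point and $\delta>0$ is infinitesimal. The new point is inside the polytope and lies on none of the finitely many
planes that occur in the construction. Each test still takes constant time, and a closed cell containing the new point
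contains $q$.

\section{Proof of Lemma~\ref{lem:pierced}}\label{app:pierced}

We adapt the priority search that Cheng and Janardan~\cite{cj92} used for planar segments crossing a common line.

Let $o$ be interior to all the projections, and sort the cells by height over $o$. Two convex bodies with disjoint interiors
have the same vertical order over all points interior to both projections. So the cells covering $\bar q$ appear over
$\bar q$ in the sorted order.

Build a balanced binary tree on this order. At each node, consider the union of the projections of its cells.
This union is star-shaped about $o$. Its boundary is the upper envelope, in polar coordinates, of the edges of the projections.
For $m'$ cells, this envelope of $O(m')$ segments has $O(m'\alpha(m'))$ pieces, where $\alpha$ is the inverse Ackermann
function~\cite{hs86}. We store the pieces in angular order, each labeled by its cell, and link the lists by fractional
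cascading~\cite{cg86}. This increases the space by a constant factor, and lets us locate one direction in all lists of a
$k$-node subtree containing the root in $O(\log n+k)$ time. The total space is $O(m\log^2n)$.

The \emph{representative} of a node is the cell on its envelope in the direction from $o$ to $\bar q$.
If any cell of the node covers $\bar q$, then the representative does. We discard a node whose representative does not cover
$\bar q$. We call any other node \emph{high} if the ray of $q$ meets its representative, and \emph{low} otherwise.
On each level of the tree, the low nodes precede the high ones.

We descend level by level. Among the children of the current nodes, we keep only the last low node and the first high node.
(A leaf counts as its own child.) The node containing the answer is always kept. If it is high, then an earlier high node would
contain a cell that the ray meets sooner. If it is low, then a later low node would contain a cell that is above the answer and
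yet below $q$. We inspect at most four nodes per level, so the query takes $O(\log n)$ time.

\section{Final Remarks}\label{app:final}

\subparagraph*{Nearest neighbors in 3-d.}
A Voronoi diagram is a convex subdivision. For $N$ points, its size $V$ is $O(N^2)$. Theorem~\ref{thm:main} therefore gives exact
nearest neighbor queries in $O(\log N)$ time with $O(V^{1+\eps})$ space. The same holds for power diagrams.

\subparagraph*{Polytopes in 4-d.}
Consider a 4-d convex polytope with $n$ faces. Finding its extreme vertex in a given direction is point location in its normal
fan. Testing membership is point location among the cones from an interior point over its facets, followed by one sidedness test.
As in Appendix~\ref{app:model}, each fan reduces to $O(1)$ subdivisions in 3-d. Both queries thus take $O(\log n)$ time with
$O(n^{1+\eps})$ space.

\subparagraph*{What remains.}
Both of our recursions spend $\Theta(\log n)$ time on every step, which forces polynomial fan-out. Reaching $O(\log n)$ query time
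with $n\log^{O(1)}n$ space, let alone linear space, seems to need a further idea. We also do not know how to build the structure in
almost linear time.

\end{document}
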